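\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\kd}{\mathbf{d}}
\newcommand{\bc}{\mathbf{c}}

\title{Analytically integrable symplectic billiards are ellipses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove the Birkhoff conjecture for symplectic billiards with an analytic first integral: if the symplectic billiard map of a strongly convex real-analytic table preserves a non-constant real-analytic, or meromorphic, function on the closed phase space, then the table is an ellipse. The integral may have arbitrary critical levels, and the table need not be symmetric or close to an ellipse. We show that $(a)$ a first integral near one heteroclinic orbit forces the boundary to be algebraic; $(b)$ on an algebraic table, a first integral near one grazing point forces an ellipse. This answers, in the analytic category, a question raised in \cite{BBFN} in the study of dissipative symplectic billiards.
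\end{abstract}

\section{Introduction}

The symplectic billiard, defined by Albers and Tabachnikov \cite{AT}, is the convex billiard in which area takes the place of length. Much of the work on it concerns the analogue of the Birkhoff conjecture: are ellipses the only integrable tables?

Let $\Omega\subset\mathbb{R}^2$ be a bounded strongly convex domain, that is, with positively curved boundary. Let $\gamma\colon\mathbb{R}/2\pi\mathbb{Z}\to\partial\Omega$ be the parametrization by the direction of the tangent. The symplectic billiard map acts on the cylinder $\cP=\{(t_0,t_1):0<t_1-t_0<\pi\}$ by
\[
T(t_0,t_1)=(t_1,t_2),\qquad \gamma(t_2)-\gamma(t_0)\ \text{ parallel to }\ \gamma'(t_1).
\]
For an ellipse, $T$ is \emph{totally integrable}: $\cP$ is foliated by essential invariant curves. Baracco and Bernardi \cite{BaBe} proved the converse, in the spirit of Bialy's theorem \cite{Bia}. Ellipses are also characterized among centrally symmetric tables by a foliation reaching a curve of $4$-periodic points \cite{BBN}, and among nearly elliptic tables by rational integrability \cite{Tsod}. Generic smooth tables have positive topological entropy \cite{BBG}.

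These results leave room for an integrable table with separatrices and islands. For Birkhoff billiards this is exactly what a non-circular ellipse is. Its first integral turns into a Lyapunov function under dissipation, and Bernardi, Florio and Leguil \cite{BFL} used this to determine the Birkhoff attractor for every rate of dissipation. Baracco, Bernardi, Florio and Nardi \cite[Section 2.3]{BBFN} ask whether any tables play this role for symplectic billiards. They point out, as does \cite{Tsod}, that it is open whether a symplectic billiard can be integrable without being totally integrable. Our main result settles this for analytic tables and integrals.

\begin{theorem*}
Let $\Omega$ be strongly convex with real-analytic boundary. If $T$ has a non-constant real-analytic or meromorphic first integral on the closure of $\cP$, then $\Omega$ is an ellipse.
\end{theorem*}

The precise statement, Theorem \ref{main}, needs the integral at only one boundary point of $\cP$. It follows that ellipses are the only analytic tables whose dissipative symplectic billiard maps share an analytic Lyapunov function (Corollary \ref{lyap}).

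By \cite{BaBe}, every table other than an ellipse has a heteroclinic orbit (Section \ref{prelim}). The core of the paper is the following statement, proved as Theorem \ref{hetero}.

\begin{theorem*}
If $\partial\Omega$ is analytic and $T$ has a meromorphic first integral near the closure of a heteroclinic orbit, then $\partial\Omega$ is algebraic.
\end{theorem*}

The difficulty is that an analytic oval comes with only a thin complex neighbourhood, and beyond it the next bounce may be multivalued. In Section \ref{indep} we show that, on a transcendental table, the jets of the boundary at successive bounces are as algebraically independent as the reflection law allows. In Section \ref{ends} we deduce that the inner bounces of a finite orbit are \emph{rational} functions of data attached to its two ends. Along a heteroclinic orbit both ends stay regular for all complex times of the flow of the integral. In Section \ref{sep} this yields a rational parametrization of the boundary.

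Section \ref{alg} deals with algebraic tables, for which a local integral suffices (Theorem \ref{algthm}).

\begin{theorem*}
If $\partial\Omega$ is algebraic and $T$ has a non-constant analytic first integral near one point of the diagonal $t_0=t_1$, then $\Omega$ is an ellipse.
\end{theorem*}

Let us compare with Birkhoff billiards. There, after the results of \cite{KS,BM22} among others, the preprints \cite{OAI} prove that a foliation near the boundary forces an ellipse. We use none of their results, which concern the Euclidean reflection law. However, we owe to \cite{OAI} the idea that a finite chain of reflections is algebraically determined by its endpoint jets, and that this can be seen where the impacts coalesce. Our way to a rational determination, through a transcendence theorem in the style of Ax \cite{Ax}, seems to be new. Continuing a separatrix to all complex times goes back to Ushiki \cite{Ush}. Reading obstructions at complex singular and inflection points is the method used for polynomial integrals in \cite{Bol,Tab,BM17,Glu}.

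Two forms of the conjecture are not settled here: the one for merely smooth tables or integrals, and the one in which a transcendental table is assumed integrable only in a thin collar of the boundary.

\section{Preliminaries}\label{prelim}

This section collects the dynamical and algebraic tools. Throughout, $\Omega$ is strongly convex with real-analytic boundary, and $[\cdot,\cdot]$ is the determinant. We call $\partial\Omega$ \emph{algebraic} if it lies on an algebraic curve, and \emph{transcendental} otherwise.

\subsection{Symplectic billiards}

The map $T$ is a twist map preserving $\omega=[\gamma'(t_0),\gamma'(t_1)]\,dt_0\wedge dt_1$, see \cite{AT}. The function $t\mapsto[\gamma'(t_1),\gamma(t)]$ takes the same value at $t_0$ and $t_2$, and its critical points $t_1$ and $t_1+\pi$ are non-degenerate. Hence $T$ extends analytically across both boundary circles of $\cP$. It fixes the diagonal pointwise. Near each boundary circle,
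\begin{equation}\label{graze}
\delta\circ T=\delta+O(\delta^2),
\end{equation}
where $\delta=t_1-t_0$ or $\delta=\pi-(t_1-t_0)$ respectively.

\begin{definition}
A \emph{meromorphic first integral} on an invariant open set is a function $H$ which is locally a quotient of real-analytic functions, is nowhere locally constant, and satisfies $H\circ T=H$. A non-periodic point $P$ is \emph{heteroclinic} if, for some $q\ge1$, the sequence $T^{nq}P$ has limits $P^\pm\in\cP$ as $n\to\pm\infty$.
\end{definition}

\begin{lemma}\label{exists}
If $\Omega$ is not an ellipse, then $T$ has a heteroclinic point.
\end{lemma}

\begin{proof}
Let $\rho\in(0,1/2)$ be rational. By Aubry--Mather theory \cite{Bang}, either the maximizing periodic orbits of rotation number $\rho$ fill an invariant graph, or they leave a gap whose sides are joined by a heteroclinic orbit. Suppose that the first case occurs for every $\rho$.

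These graphs are ordered by $\rho$, and uniformly Lipschitz by Birkhoff's estimate. Their one-sided limits at any $\rho\in[0,1/2]$ are invariant graphs of rotation number $\rho$. For $0<\rho<1/2$ the two limits coincide. Indeed, an invariant graph is the only one with its rotation number if this number is irrational or the graph consists of periodic points, see \cite{FLC}.

On the limit graph at $\rho=0$ or $1/2$, every point satisfies $\sum_{j\ge0}\delta(T^jP)<\infty$. If $\delta(P)>0$, then \eqref{graze} gives $1/\delta(T^jP)=O(j)$, a contradiction. So these two graphs are the boundary circles, and $T$ is totally integrable. By \cite{BaBe}, $\Omega$ is an ellipse.
\end{proof}

\subsection{Contact forms}

Write $X_j=(x_j,y_j)=\gamma(t_j)$ for the bounces, viewed as analytic functions on the closed phase space. An arc of $\partial\Omega$ is the graph of a function $y(x)$, holomorphic on a disc, with $y''\ne0$. With $y_j'=y'(x_j)$, the reflection law reads
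\begin{equation}\label{law}
y_{j+1}-y_{j-1}=\mu_j\,y_j',\qquad \mu_j:=x_{j+1}-x_{j-1}.
\end{equation}
We use finitely many bounces at a time. They are holomorphic on a connected complex neighbourhood $U$ of a diagonal point $x_0=x_1=x_*$, and
\[
x_j=x_0+ju+O(u^2),\qquad u:=x_1-x_0 .
\]
In particular $dx_i\wedge dx_j\not\equiv0$ for $i\neq j$. We shall freely shrink $U$ and move $x_*$ slightly. \emph{Generic} means outside a proper analytic subset.

Let $\cM$ be the field of meromorphic functions on $U$. Let $\kd$ be the universal derivation of the abstract field $\cM$ over $\CC$, with values in the $\cM$-vector space of K\"ahler differentials. Recall that functions are algebraically independent if and only if their images under $\kd$ are linearly independent. For a non-constant $\xi$ and a function $f$ of one variable, define the \emph{contact form}
\[
\theta_\xi(f)=\kd\big(f(\xi)\big)-f'(\xi)\,\kd\xi,\qquad \theta_j:=\theta_{x_j}.
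\]
Contact forms are in the kernel of the $\cM$-linear map $\kd g\mapsto dg$ to ordinary $1$-forms.

Take two consecutive $x_j$ as coordinates. The corresponding partial derivatives $\partial_1,\partial_2$ act on K\"ahler differentials by $\partial(g\,\kd h)=\partial g\,\kd h+g\,\kd\partial h$. This gives a module over the ring $\cM[\partial_1,\partial_2]$ of differential operators, in which
\begin{equation}\label{prolong}
\partial\,\theta_\xi(f)=(\partial\xi)\,\theta_\xi(f').
\end{equation}
Thus $\theta_\xi(f)=0$ if and only if $f$ is algebraic. Moreover, $\theta_\xi(f)$ generates a submodule of finite dimension over $\cM$ if and only if $f$ is \emph{differentially algebraic}, that is, solves a polynomial differential equation.

Applying $\kd$ to \eqref{law} gives
\begin{equation}\label{dlaw}
(y'_{j+1}-y'_j)\,\kd x_{j+1}=\mu_jy_j''\,\kd x_j-(y'_j-y'_{j-1})\,\kd x_{j-1}+\theta_{j-1}(y)+\mu_j\theta_j(y')-\theta_{j+1}(y).
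\end{equation}
Let $K\supset\CC(x,y)$ be a field of meromorphic functions of $x$, closed under $d/dx$. Put $K_j=\{f(x_j):f\in K\}$, and let $\Theta_j$ be the span of $\theta_j(K)$. By \eqref{dlaw}, the differentials of the compositum $K_0\cdots K_m$ span
\begin{equation}\label{span}
\cM\,\kd x_0\oplus\cM\,\kd x_1\oplus(\Theta_0+\dots+\Theta_m).
\end{equation}

The next lemma is a form of Abel's method in web geometry \cite{PP}. By \eqref{prolong}, it applies when $\omega_i$ is a combination of forms $\theta_{\xi_i}(f)$ and the $d\xi_i$ are pairwise non-proportional.

\begin{lemma}\label{abel}
Let $D_1,\dots,D_r$ be pairwise non-proportional, non-zero meromorphic vector fields. In an $\cM[\partial_1,\partial_2]$-module, let $\omega_i$ be an $\cM$-linear combination of elements killed by $D_i$. If $\sum\omega_i=0$, then each $\omega_i$ generates a finite-dimensional submodule.
\end{lemma}

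\begin{proof}
A monic polynomial in $D_i$ kills $\omega_i$. So the characteristic variety of the module generated by $\omega_i$ lies in the line where the symbol of $D_i$ vanishes. This module is contained in the sum of the other ones, so its characteristic variety also lies in the union of the other lines. It is therefore contained in the origin, which means that the dimension is finite.
\end{proof}

An irreducible analytic germ in an affine variety is \emph{Nash} if it has the same dimension as its Zariski closure. We recall a standard fact.

\begin{lemma}\label{nash}
If $A$ is a Nash germ and $Y$ is algebraic, the irreducible components of $A\cap Y$ are Nash.
\end{lemma}

\begin{proof}
The germ $A$ is a branch of its Zariski closure, hence the image of the germ of the normalization at one point. So $A\cap Y$ is the image of a germ of an algebraic set under a finite algebraic map. The components of that germ are Nash, and finite maps preserve dimension.
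\end{proof}

\section{Independence of the bounces on a transcendental table}\label{indep}

The aim of this section is to show that the sum in \eqref{span} is direct. On an algebraic table, the billiard orbits and the sequences that turn back, $X_{j+1}=X_{j-1}$, are separated by algebraic equations. The point of the proof is that on a transcendental table they are not.

\begin{theorem}\label{AS}
Let $y$ be transcendental. Let $K\supset\CC(x,y)$ be closed under $d/dx$ and finitely generated as a field, of transcendence degree $d+1$ over $\CC$. For every $m\ge1$, the field $K_0\cdots K_m$ has transcendence degree $2+(m+1)d$. Equivalently, the sum $\Theta_0+\dots+\Theta_m$ is direct.
\end{theorem}

\begin{proof}
The equivalence follows from \eqref{span} and $\dim\Theta_j=d$. We divide the proof into four steps.

\medskip\noindent\emph{Step 1: deforming the boundary.}
Choose a smooth affine variety $M$ with function field $K$, on which $x$, $y$ and the vector field $d/dx$ are regular. Evaluation at $x$ defines a Zariski dense integral curve of this field. Near a generic point $x_*$ of the curve take flow-box coordinates $(x,c)$, $c\in\CC^d$, in which the curve is $c=0$, and write $y=y_c(x)$. Since $y$ is transcendental, $dx\wedge dy\not\equiv0$ on $M$. So we may assume that the linear form
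\[
\nu:=\partial_c\,y_c(x_*)|_{c=0}
\]
on $\CC^d$ is non-zero.

Let $O\in M^{m+1}$ be the point with all components $(x_*,0)$. A \emph{chain} is a point $(x_j,c_j)_{0\le j\le m}$ near $O$ satisfying the algebraic equations
\begin{equation}\label{chain}
y_{c_{j+1}}(x_{j+1})-y_{c_{j-1}}(x_{j-1})=y'_{c_j}(x_j)\,(x_{j+1}-x_{j-1}),\qquad 0<j<m.
\end{equation}
The differential of the $j$-th equation at $O$ is $\nu(dc_{j+1}-dc_{j-1})$. Put $\bc=(c_0,\dots,c_m)$.

For $\bc=0$, each equation has two solutions $x_{j+1}$: the next bounce, and $x_{j-1}$. Hence the chains with $\bc=0$ form the surfaces
\[
L_\pi=\{(x_{\pi(0)},\dots,x_{\pi(m)}):\ (x_j)\text{ is a billiard orbit}\},
\]
indexed by the \emph{walks} $\pi\colon\{0,\dots,m\}\to\mathbb{Z}$ with steps $\pm1$. Near a point of $L_\pi$ off the diagonal, the chains form a manifold with coordinates $(x_0,x_1,\bc)$, by the implicit function theorem.

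Let $L=L_{\rm id}$ and let $V$ be its Zariski closure. We must show that $\dim V=2+(m+1)d$. Since $dx_i\wedge dx_j\not\equiv 0$ on $L$, the variety $V$ dominates every pair of factors $M^2$. This settles $m=1$, and we proceed by induction.

The coordinate fields $\partial/\partial x_0$ and $\partial/\partial x_1$ on the manifold of chains are restrictions of rational vector fields on $M^{m+1}$, as one sees by differentiating \eqref{chain}. They are tangent to $L$, hence to $V$. So, near a generic point of $L$, the variety $V$ consists of the chains with $\bc\in\Sigma$, where $\Sigma$ is a smooth germ at $0\in(\CC^d)^{m+1}$. Dominant maps are generically submersions. Therefore $\cN:=T_0\Sigma$ surjects
\begin{equation}\label{onto}
\text{onto any two factors $\CC^d$, onto the first $m$ factors, and onto the last $m$ factors.}
\end{equation}
It remains to prove that $\cN=(\CC^d)^{m+1}$.

\medskip\noindent\emph{Step 2: folding.}
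Let $\cC$ be the germ at $O$ of the set of chains with $\bc\in\Sigma$, and let $\cC^+$ be its irreducible component containing $L$. By analytic continuation along $L$ minus the diagonal, $\cC^+\subset V$. The dimensions agree, so the branches of $\cC^+$ are Nash. Call a walk \emph{admissible} if $L_\pi\subset\cC^+$. We prove two facts.

\smallskip
$(i)$ \emph{Every walk on $\{0,\dots,m-1\}$, or on $\{1,\dots,m\}$, has an admissible extension.}
Forget $x_m$ and the last equation. By \eqref{onto}, the other equations have independent differentials on $\CC^m\times\Sigma$. They define a smooth germ $B$ of dimension $\dim\cC^+$. The last equation has a double root in $x_m$ at $O$, so $\cC^+\to B$ is finite, hence onto. This proves the first case, and the second is symmetric.

\smallskip
$(ii)$ \emph{If $\pi$ is admissible, is not monotone, and takes the value $\pi(i)$ only once, then $\cN$ contains the $i$-th factor.}
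Let $Y$ be the Zariski closure of $L_\pi$. The walk visits at most $m$ sites. By induction, near a generic point of $L_\pi$, the variety $Y$ is the manifold of the points $(x_{\pi(j)},b_{\pi(j)})_j$, where $(x_l,b_l)_l$ is an arbitrary chain indexed by those sites. By Lemma \ref{nash}, a component of $\cC^+\cap Y$ containing $L_\pi$ has dimension $\dim Y$. So $\cC^+$ contains this manifold. That is, $(b_{\pi(j)})_j\in\Sigma$ for all small $(b_l)$, which proves $(ii)$.

\smallskip
By \eqref{onto}, it is enough to show that $\cN$ contains either the factor $0$, or all the factors $0<i<m$.

\medskip\noindent\emph{Step 3: the case $m\ne3$.}
Consider the walks $\pi_i(j)=-|j-i|$, for $0<i<m$. If $\cC$ is irreducible, they are all admissible and $(ii)$ concludes. This covers $m=2$, where $\cC$ is smooth by \eqref{onto}.

Let $m\ge4$. If $i\le m-3$, both extensions of $\pi_i|_{\{0,\dots,m-1\}}$ take the value $0$ only once. By $(i)$ and $(ii)$, $\cN$ contains the $i$-th factor. The case $i\ge3$ is symmetric. Only $m=4$, $i=2$ is left. One of the walks $(-2,-1,0,-1,-2)$ and $(-2,-1,0,-1,0)$ is admissible. The first gives the factor $2$, and the second gives the factor $0$.

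\medskip\noindent\emph{Step 4: the case $m=3$.}
We show that $\cC$ is irreducible. Let $g_c(p)$ be the critical value of $x\mapsto y_c(x)-px$. Use the slopes $p_j=y'_{c_j}(x_j)$, $j=1,2$, as coordinates. By the Morse lemma, $\cC$ is given over the smooth germ $\CC^2\times\Sigma$ by $w_0^2=\Delta_0$, $w_3^2=\Delta_3$, where
\begin{align*}
\Delta_0&=g_{c_2}(p_2)+(p_1-p_2)g'_{c_2}(p_2)-g_{c_0}(p_1),\\
\Delta_3&=g_{c_1}(p_1)+(p_2-p_1)g'_{c_1}(p_1)-g_{c_3}(p_2).
\end{align*}
Both functions have non-zero differential by \eqref{onto}, so they are prime. Unless they differ by a unit, none of $\Delta_0$, $\Delta_3$, $\Delta_0\Delta_3$ is a square, and $\cC$ is irreducible.

Suppose that they differ by a unit. Fix $a\in\CC^d$ with $\nu(a)\neq0$. By \eqref{onto}, $\Sigma$ contains a holomorphic family $\bc=(\varepsilon a,\,c,\,0,\,c_3(\varepsilon,c))$. Taking $\varepsilon=0$ and $p_1=p_2$ gives $g_{c_3(0,c)}=g_c$. Put $g=g_0$. Let $\dot g$ and $b$ be the derivatives of $g_{\varepsilon a}$ and $g_{c_3(\varepsilon,c)}$ at $\varepsilon=0$. The first does not vanish, hence neither does the second. With $p_1=p-v/2$ and $p_2=p+v/2$, the equations $\Delta_0=0$ and $\Delta_3=0$ become
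\[
\varepsilon=-\frac{v^2}{2}\,\frac{g''(p+v/6)}{\dot g(p-v/2)}+O(v^4),
\qquad
\varepsilon=-\frac{v^2}{2}\,\frac{g_c''(p-v/6)}{b(p+v/2)}+O(v^4).
\]
The terms in $v^2$ give $b=\dot g\,g_c''/g''$. The terms in $v^3$ then give
\[
(\log\dot g)'=\tfrac13(\log g'')'-\tfrac23(\log g_c'')'.
\]
The left side does not depend on $c$. Hence $g_c''/g''$ is independent of $p$, and $\dot g$ is a non-zero constant multiple of $w:=(g'')^{-1/3}$. The first fact shows that $\dot g''$ is a constant multiple of $g''$. So $w''=Cw^{-3}$ for some constant $C$, whence $(w^2)'''=0$. Thus $g''=Q^{-3/2}$ with $Q$ a polynomial of degree at most $2$. Then $g$, and so $y$, is algebraic, a contradiction.
\end{proof}

\section{Recovering an orbit from its ends}\label{ends}

In this section we express the inner bounces of a finite orbit through its ends. Fix $n\ge1$, consider $X_{-1},\dots,X_{n+2}$, and let $W=\sum_{j=0}^n[X_j,X_{j+1}]$ be the action. By the reflection law,
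\begin{equation}\label{action}
dW=[dX_0,X_{-1}]+[X_{n+2},dX_{n+1}].
\end{equation}
Let $\cE$ be the field generated over $\CC$ by $W$, the coordinates of $X_{-1},X_0,X_{n+1},X_{n+2}$, and all their partial derivatives with respect to $(x_{-1},x_0)$. Let $\cF$ be generated by the $x_j$ and $y^{(r)}(x_j)$, for $-1\le j\le n+2$ and $r\ge0$. By \eqref{law}, $\cF$ is closed under these derivatives, so $\cE\subset\cF$. Both are fields of meromorphic functions near the whole closed phase space, and identities between their elements can be checked on $U$.

\begin{theorem}\label{determ}
If $\partial\Omega$ is transcendental, then $\cF=\cE$.
\end{theorem}

We split the proof in two parts, showing first that the extension is algebraic and then that it has degree one.

\begin{lemma}\label{norel}
Let $y$ be transcendental and let $f_1,\dots,f_n$ be holomorphic near $x_*$. If $\sum_{j=1}^n\mu_jf_j(x_j)=0$, then all $f_j$ vanish.
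\end{lemma}

\begin{proof}
Let $k$ be the last index with $f_k\ne0$. Apply $\kd$, and eliminate $\kd x_j$ for $j\ge2$ by \eqref{dlaw}. By \eqref{span} we obtain $\omega_0+\dots+\omega_{k+1}=0$. Here $\omega_j$ is $\mu_j\theta_j(f_j)$ plus a combination of $\theta_j(y)$ and $\theta_j(y')$, with $f_0=f_{k+1}=0$, and
\[
\omega_{k+1}=-\frac{f_k(x_k)}{y'_{k+1}-y'_k}\,\theta_{k+1}(y)\ne0.
\]
By Lemma \ref{abel}, $y$ is differentially algebraic, and then so are all the $f_j$. Together with $x$ and their derivatives, they generate a finitely generated field $K$. The relation contradicts Theorem \ref{AS}.
\end{proof}

\begin{lemma}\label{algebraic}
If $y$ is transcendental, then $\cF$ is algebraic over $\cE$.
\end{lemma}

\begin{proof}
Let $Q$ be the span of $\kd\cF$ modulo the span of $\kd\cE$. We must show that this module is zero. By \eqref{dlaw} it is spanned by the $\theta_j(y^{(r)})$ with $1\le j\le n$. In $Q$,
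\[
0=\kd W=\sum_{j=1}^n[\kd X_j,X_{j+1}-X_{j-1}]=-\sum_{j=1}^n\mu_j\theta_j(y).
\]
By Lemma \ref{abel}, $Q$ has finite dimension. So it is a flat meromorphic connection on $U$. Choose a basis, and move $x_*$ so that the connection matrices and the coordinates of the $\theta_j(y)$ have poles only on the diagonal.

If $Q\ne0$, the dual connection has a non-zero horizontal section $\phi$ on a simply connected domain $\{|x_0-x_*|<\varrho,\ |u|<\varrho,\ \operatorname{Re}u>0\}$. By \eqref{prolong},
\[
d\,\phi(\theta_j(y^{(r)}))=\phi(\theta_j(y^{(r+1)}))\,dx_j .
\]
Thus $\phi(\theta_j(y))$ is locally a function $f_j(x_j)$, and $\phi(\theta_j(y^{(r)}))=f_j^{(r)}(x_j)$. Restricting to a slice $u=u_0$ with $0<u_0\ll\varrho$, we see that $f_j$ is holomorphic on $|x-x_*|<\varrho/2$. The relation $\sum\mu_jf_j(x_j)=0$ holds near the centre of this slice, hence up to the diagonal. By Lemma \ref{norel} all $f_j$ vanish. So $\phi=0$, a contradiction.
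\end{proof}

\begin{proof}[Proof of Theorem \ref{determ}]
Let $\sigma$ be an $\cE$-embedding of $\cF$ into an algebraic closure of $\cM$. By Lemma \ref{algebraic}, it suffices to show that $\sigma$ is the inclusion. Derivations extend uniquely to algebraic extensions, so $\sigma$ commutes with them. It is then enough to show that $\sigma$ fixes each $X_j$.

Suppose not, and shift the indices so that $X_1$ is the first bounce that is moved. Put $Z=(\xi,\eta)=\sigma(X_1)$. Then $\xi$ is non-constant and $d\xi\wedge d\eta=0$. By \eqref{law}, $Z$ lies on the line $\ell$ of slope $y'(x_0)$ through $X_{-1}$ and $X_1$. Moreover $Z\ne X_1$, and $Z\ne X_{-1}$ because $\sigma$ is injective.

\medskip\noindent\emph{The point $Z$ near the diagonal.}
Near a generic diagonal point, a branch of $Z$ is a holomorphic map of $(x_0,u^{1/k})$ to $\mathbb{CP}^2$, for some $k$, of rank at most one. For $u=0$ it lies on the tangent line at $X_0$. These lines have no common point, so $Z|_{u=0}$ is non-constant. By the constant rank theorem, after moving $x_*$, the maps $Z$ and $Z|_{u=0}$ have the same image. It is the graph of a holomorphic function $\tilde y$.

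Suppose that for $u=0$ the line $\ell$ is always tangent to this graph at $Z$. Then $Z|_{u=0}$ is the envelope of these lines, that is, $X_0$. So $\tilde y=y$ and $Z$ is one of $X_{\pm1}$, which is excluded. We may therefore assume that the intersection is transverse. Then $Z$ is a holomorphic function of $\ell$, and $\xi\in\cM$.

On the diagonal, $d\xi$ is a non-zero multiple of $dx_0$, so $d\xi\wedge dx_j\not\equiv0$ for $j\neq0$. The same holds for $j=0$, since $\ell$ moves parallel to itself when $x_0$ is fixed.

Let $K=\CC(x,y,y',\dots)$. The field $\tilde K$ generated by $\xi$ and the $\tilde y^{(r)}(\xi)$ is isomorphic to $K_1$ through $\sigma$, and is algebraic over $\cF$. By \eqref{span},
\[
0\ne\theta_\xi(\tilde y)\in\sum_j\Theta_j .
\]
Lemma \ref{abel} shows that $\tilde y$, hence also $y$, is differentially algebraic. So Theorem \ref{AS} applies to $K$.

\medskip\noindent\emph{Folding the orbit.}
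Take $M$ and $(x,c)$ as in Step 1 of the proof of Theorem \ref{AS}. Likewise take $\tilde M$ and $(\xi,\tilde c)$ for $\tilde K$. Let $I$ be the set of indices of our bounces, and let $\tilde V\subset M^I\times\tilde M$ be the Zariski closure of the set of billiard orbits together with their point $Z$. It is generically finite over $V$.

By Theorem \ref{AS}, near a generic orbit $V$ is the manifold of all chains, and $\tilde V$ is a graph over it. As in Step 1, $\tilde V$ is invariant under the vector fields which move $x_0,x_1$ and keep $\bc,\tilde c$ fixed. So on this graph $\tilde c=\varphi(\bc)$, for a holomorphic germ $\varphi$ with $\varphi(0)=0$.

The germ at $O$ of the set of all chains is smooth, because the equations \eqref{chain} have independent differentials. To each such chain associate the point of the curve $\tilde c=\varphi(\bc)$ which lies over the line through $X_1$ of slope $y'_{c_0}(x_0)$. By transversality this is a holomorphic map to $\tilde M$. By analytic continuation its graph lies in $\tilde V$, so it is Nash.

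Restrict this map to the zigzag chains, in which all even components agree and all odd components agree. They satisfy \eqref{chain} trivially and form a germ of $M^2$. By Lemma \ref{nash}, the restriction is a holomorphic germ $M^2\to\tilde M$ whose components are algebraic functions. For $c_0=c_1=0$, it sends both $(x_0,x_1)$ and $(x_0,x_{-1})$ to our point $Z$ of $\tilde M$. The set $c_0=c_1=0$ is Zariski dense in $M^2$. Hence $\tilde K$ is algebraic over $K_0K_1$ and over $K_{-1}K_0$. By Theorem \ref{AS},
\[
\theta_\xi(\tilde y)\in(\Theta_0+\Theta_1)\cap(\Theta_{-1}+\Theta_0)=\Theta_0 .
\]
But $x_0$ and $\xi$ are independent variables, so $K_0$ and $\tilde K$ are algebraically independent over $\CC$. Thus $\theta_\xi(\tilde y)=0$, a contradiction.
\end{proof}

\section{Integrable heteroclinic orbits}\label{sep}

We now apply Theorem \ref{determ} to long pieces of a heteroclinic orbit, whose ends lie close to periodic points. These points need not be hyperbolic.

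\begin{theorem}\label{hetero}
Let $P$ be a heteroclinic point. If $T$ has a meromorphic first integral $H$ on an invariant open set containing the closure of the orbit of $P$, then $\partial\Omega$ is algebraic.
\end{theorem}

\begin{proof}
\emph{The separatrix.}
The indeterminacy points of the complexified $H$ are isolated and form an invariant set. Since the orbit of $P$ accumulates at $P^-$, the point $P$ is not one of them. Replacing $H$ by $H-H(P)$ or $1/H$, assume that $H(P)=0$. For the same reason, $P$ is a smooth point of the reduced complex curve $\{H=0\}$.

This curve has finitely many real half-branches at $P^\pm$. Replace $q$ by a multiple, so that $T^q$ preserves each of them. Then $T^{nq}P$ tends to $P^\pm$ along one half-branch, and near $P^\pm$ this half-branch has no fixed point of $T^q$. Consider the smooth real points of $\{H=0\}$ which are neither indeterminate nor fixed by $T^q$. Let $\Gamma$ be the component of this set containing the half-branch at $P^-$. It is a $T^q$-invariant open arc. So it contains all the $T^{nq}P$, and its two ends are the two half-branches.

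Near $\Gamma$ write $H=\pm h^k$, with $h$ an analytic submersion. After doubling $q$ we have $h\circ T^q=h$. Let $\Psi(\tau,h)$ be the time-$\tau$ Hamiltonian flow of $h$, started on a transversal through $P$ parametrized by $h$. This flow commutes with $T^q$, so
\begin{equation}\label{shift}
T^q\,\Psi(\tau,h)=\Psi(\tau+\tau_0(h),h).
\end{equation}
Changing the sign of $h$ if necessary, $\tau_0(0)>0$. In particular $\tau$ runs over all of $\mathbb{R}$ along $\Gamma$.

\medskip\noindent\emph{Complex time at the ends.}
Let $s$ parametrize the complex branch at $P^-$, with $s>0$ on $\Gamma$. Near $P^-$, $H$ is the $k$-th power of a reduced equation of this branch, times a meromorphic function not identically $0$ or $\infty$ on it. Hence, on the branch,
\[
d\tau=\omega/dh=s^{-\beta}g(s)\,ds,
\]
with $\beta$ rational, $g$ holomorphic and $g(0)>0$. Since $\tau\to-\infty$ as $s\to0$, we have $\beta\ge1$. There are two cases.
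\begin{itemize}
\item[$(i)$] If $\beta=1$, then $e^{\tau/g(0)}$ is a local coordinate on the branch.
\item[$(ii)$] If $\beta>1$, then $\tau\sim-g(0)s^{1-\beta}/(\beta-1)$ on every sector of bounded opening. So $s(\tau)$ continues to $\{|\tau|>r_0,\ |\arg(-\tau)|<2\pi\}$ for some $r_0$, and tends to $0$ at infinity.
\end{itemize}
In both cases, by holomorphic dependence of the flow on initial conditions, $\Psi$ continues to a neighbourhood of $\{\operatorname{Re}\tau<-r_0\}\times\{0\}$, with values in a small complex neighbourhood of $P^-$. The same holds at $P^+$ for $\operatorname{Re}\tau>r_0$.

\medskip\noindent\emph{Conclusion.}
Suppose that $\partial\Omega$ is transcendental, and write $X_j(\tau,h)=X_j\circ\Psi$. Fix a strip $S=\{|\operatorname{Re}\tau|<r\}$. For $N$ large, \eqref{shift} shows that
\[
X_{-Nq},\quad X_{-Nq+1},\quad X_{Nq},\quad X_{Nq+1}
\]
are holomorphic near $S\times\{0\}$. By \eqref{action}, so is the corresponding action. Thus every element of the field $\cE$ of this orbit segment is meromorphic near $S\times\{0\}$. By Theorem \ref{determ}, so are $X_0$ and $X_1$.

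As $r$ is arbitrary, $X_0(\tau,0)$ and $X_1(\tau,0)$ are meromorphic on $\CC$. At least one of them, call it $X(\tau)$, is non-constant. If case $(ii)$ occurs at either end, $X$ is bounded near infinity, hence rational. Otherwise $X$ has the period $2\pi i g(0)$ and is bounded for large $|\operatorname{Re}\tau|$, so it is a rational function of $e^{\tau/g(0)}$. In both cases an arc of $\partial\Omega$ is algebraic, a contradiction.
\end{proof}

\section{Algebraic tables}\label{alg}

This section is devoted to the following statement.

\begin{theorem}\label{algthm}
Let $\partial\Omega$ be algebraic. If $T$ has a non-constant holomorphic first integral $H$ near a point of the diagonal, then $\Omega$ is an ellipse.
\end{theorem}

Let $\cS$ be the normalization of the irreducible complex projective curve containing $\partial\Omega$, and $X\colon\cS\to\CC^2$ the corresponding meromorphic map. Call a point of $\cS$ \emph{regular} if $X$ is finite and $[X',X'']\ne0$ there. The regular points form a connected set with finite complement. Over this set, $T$ is holomorphic near the diagonal. We first carry $H$ to the other points of $\cS$, and then examine it there.

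\subsection{Continuation along the diagonal}

Near a regular point let $z$ be an affine arc length, $[X',X'']=1$. Then $[X'(z),X(z+u)-X(z)]=u^2/2+O(u^4)$. So, in the coordinates $z=z_0$ and $u=z_1-z_0$,
\begin{equation}\label{laz}
T(z,u)=(z+u,\ u+O(u^3)).
\end{equation}

\begin{lemma}\label{prop}
The germ $H$ continues analytically along every path of regular points in the diagonal.
\end{lemma}

\begin{proof}
Suppose that \eqref{laz} holds for $|z|\le3\varrho$, and that $H$ is holomorphic for $|z|,|u|<5\delta$, with $\delta\ll\varrho$. It suffices to continue $H$ along every radius of the disc $|z|\le\varrho$. After rotating $z$ and $u$, we may take the radius $[0,i\varrho]$.

For $0<r\ll\delta$, put
\[
D(\varepsilon,\zeta,w)=\big(\zeta+i\varepsilon(1-w^2),\ rw\big),\qquad 0\le\varepsilon\le\varrho,\quad |\zeta|<\delta .
\]
If $|w|=1$, then $i(1-w^2)=2w\operatorname{Im}w$. For integers $n$ with $|nr-2\varepsilon\operatorname{Im}w|<\delta$, iteration of \eqref{laz} gives
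\[
T^{-n}D=\big(\zeta+(2\varepsilon\operatorname{Im}w-nr)w+O(r),\ rw+O(r^2)\big).
\]
This point is in the domain of $H$. The allowed $n$ are consecutive, so $\tilde H:=H\circ T^{-n}\circ D$ does not depend on $n$. It is holomorphic on a neighbourhood of $[0,\varrho]\times\{|\zeta|<\delta\}\times\{|w|=1\}$.

For small $\varepsilon$ we may take $n=0$. Then the Laurent coefficients of $\tilde H$ of negative degree in $w$ vanish, and $\partial_\varepsilon\tilde H=i(1-w^2)\partial_\zeta\tilde H$. By analyticity both facts hold for all $\varepsilon$. The first extends $\tilde H$ to $|w|\le1$. The second says that, near $\zeta=w=0$, it is locally a function of the point $D$. This is the required continuation.
\end{proof}

\subsection{Singular and inflection points}

At any point of $\cS$, a complex affine change of the plane and a choice of local parameter give
\[
X(s)=\big(s^a,\ s^b(1+O(s))\big),
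\]
where $a<b$ are non-zero integers. The point is regular exactly when $(a,b)=(1,2)$. We shall show that, under the hypothesis of Theorem \ref{algthm}, \emph{every point with $a+b>0$ is regular}.

Fix such a point, so that $b>|a|$. Replacing $s$ by $s^3$, assume that $\kappa:=(a+b)/3$ is an integer. Describe pairs of nearby points by $s_0=s$ and $s_1=se^v$. The function
\[
R(s,v)=\frac{[sX'(s),\,X(se^v)-X(s)]}{ab\,s^{a+b}}
\]
is holomorphic near $(0,0)$, and
\[
R(v):=R(0,v)=\frac{e^{bv}-1}{b}-\frac{e^{av}-1}{a}.
\]
For small $s$, the function $R(s,\cdot)$ has a non-degenerate critical point at $0$. Let $\iota$ be the holomorphic involution which fixes $s$ and exchanges the two points with the same value of $R$. Then $T(s,v)=\iota(se^v,-v)=(se^v,v+O(v^2))$ is holomorphic near $(0,0)$, and $\iota T\iota=T^{-1}$. Both $T$ and $\iota$ preserve $\omega=ab\,s^{a+b-1}\,ds\wedge dR$.

\begin{lemma}\label{blow}
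There is a first integral $s^\kappa A(s,v)$, with $A$ holomorphic near $(0,0)$. Moreover $A(0,v)^2=\Phi(R(v))$, where $\Phi$ is holomorphic with a simple zero at $0$, and
\begin{equation}\label{phi}
\Phi(R(v))=e^{2\kappa v}\,\Phi(R(-v)).
\end{equation}
\end{lemma}

\begin{proof}
We use a formal interpolating Hamiltonian, as in \cite{MM}. Let $\mathcal{O}$ be the ring of holomorphic functions on a small disc centred at $s=0$. The operator $T^*-1$ raises the order in $v$ on $\mathcal{O}[[v]]$. So $\cX=\log T^*$ is a derivation, with $\cX s=sv(1+O(v))$ and $\cX v=O(v^2)$. At each order in $v$, $(T^n)^*=\exp(n\cX)$ is polynomial in $n$. Hence $\cX$ preserves every function or form that $T$ preserves.

In particular $i_\cX\omega$ is closed, and it vanishes on $v=0$. Integrating in $v$ from $0$, we get $i_\cX\omega=dG$, where $G$ is $s^{a+b}v^3$ times a unit of $\mathcal{O}[[v]]$. We have $\cX G=0$ and $G\circ\iota=-G$. So $J=G^{1/3}$ is $s^\kappa v$ times a unit, with $\cX J=0$ and $J\circ\iota=-J$.

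By Lemma \ref{prop}, continue $H$ to a diagonal point on a small circle $|s|=\varrho$. In the formal coordinates $(s,J)$ at this point, $\cX$ is a non-zero multiple of $\partial_s$. So $H$ is a power series in $J$ with constant coefficients. After subtracting a constant, rescaling and extracting a root, we have a holomorphic integral $H=J+O(J^2)$. Since $\kappa>0$, its Taylor series is $s^\kappa A$ with $A\in\mathcal{O}[[v]]$.

By Lemma \ref{prop} again, this series converges near every point of the circle. Cauchy's estimates, and the maximum principle for its coefficients, show that $A$ is holomorphic near $(0,0)$. Finally, $A(0,v)=(J/s^\kappa)|_{s=0}$ has a simple zero and is odd under $\iota$, which gives $\Phi$. Equation \eqref{phi} is the leading term in $s$ of $H^2\circ T=H^2$.
\end{proof}

\begin{lemma}\label{expo}
We have $b=2a$.
\end{lemma}

\begin{proof}
Let $v=\xi+i\eta$ with $0<\eta<\pi/b$. Since $b>|a|$,
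\[
\operatorname{Im}R(v)=e^{b\xi}\,\frac{\sin b\eta}{b}-e^{a\xi}\,\frac{\sin a\eta}{a},
\qquad 0<\frac{\sin b\eta}{b}<\frac{\sin a\eta}{a}.
\]
So $\operatorname{Im}R$ has the sign of $\xi-\xi_0(\eta)$, where $\xi_0$ is positive, tends to $0$ as $\eta\to0$, and tends to $\infty$ as $\eta\to\pi/b$. The map $R$ from the region $\xi>\xi_0(\eta)$ to the upper half-plane is proper. It has no critical point, because the zeros of $R'$ are purely imaginary. Hence it is biholomorphic. By reflection, its inverse $v(w)$ is holomorphic on $\Pi=\CC\setminus(-\infty,0]$. It continues across $(-\infty,0)$ from either side.

Put $F(w)=R(-v(w))$. For $\xi\ge\xi_0(\eta)$ we have $\operatorname{Im}R(-v)=-\operatorname{Im}R(-\xi+i\eta)>0$. So $F$ maps $\Pi$, and both sides of $(-\infty,0)$, into $\Pi$. For $w>0$ we have $0<F(w)<w$, because
\[
R(v)-R(-v)=2\Big(\frac{\sinh bv}{b}-\frac{\sinh av}{a}\Big)>0\qquad(v>0).
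\]
By Montel's theorem, $F^n\to0$ locally uniformly on $\Pi$.

Equation \eqref{phi} reads $\Phi(w)=e^{2\kappa v(w)}\Phi(F(w))$. By iteration, it continues $\Phi$ without zeros to $\Pi$, and then across $(-\infty,0)$ from either side. The two continuations agree near $0$, hence along the whole half-line. So $\Phi$ is entire, and its only zero is the simple one at $0$.

Now \eqref{phi} holds on $\CC$, so $R(v)$ and $R(-v)$ have the same zeros with multiplicity. By Hadamard's theorem, $R(v)=e^{cv}R(-v)$ for a constant $c$. Thus the set of exponents $\{0,a,b\}$ is symmetric under $x\mapsto c-x$. Since $a+b\ne0$, this forces $b=2a$.
\end{proof}

\begin{lemma}\label{ramph}
The point is regular.
\end{lemma}

\begin{proof}
By Lemma \ref{expo}, the branch is $y=x^2+\hat y(x)$, where $x=s^a$ and $\hat y$ is a Puiseux series with exponents greater than $2$. If they are all integers, the point is regular. Otherwise let $cx^\alpha$ be the first term with $\alpha\notin\mathbb{Z}$. The reflection law is
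\[
(x_1-x_0)^2-(x_0-x_{-1})^2=-\big(\hat y(x_1)-\hat y(x_{-1})-\hat y'(x_0)(x_1-x_{-1})\big).
\]
Expansion in powers of $s$, at fixed $v$, is expansion in homogeneous functions of $(x_0,x_1)$. The term of degree $1$ in $x_{-1}$ is $2x_0-x_1$, and its non-integer degrees are at least $\alpha-1$. For the parabola, $\cX$ is the generator of the shear $(x,u)\mapsto(x+u,u)$, and $J$ is proportional to $u=x_1-x_0$. So, after scaling, the square of the integral of Lemma \ref{blow} begins with $(x_1-x_0)^2$.

Let $h_\beta$ be its term of degree $\beta$, and put $h_\beta(t)=h_\beta(t,t+1)$. This is $t^\beta$ times a convergent series in $1/t$. Compare the terms of non-integer degree, in increasing order, in $H^2(x_0,x_1)=H^2(x_{-1},x_0)$. For $\beta<\alpha$ we find $h_\beta(t)=h_\beta(t-1)$, so $h_\beta=0$. In degree $\alpha$ we find
\[
h_\alpha(t)-h_\alpha(t-1)=c\big((t+1)^\alpha-(t-1)^\alpha-2\alpha t^{\alpha-1}\big).
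\]
Hence the convergent series $f(t)=h_\alpha(t)-ct^\alpha-c(t+1)^\alpha$ solves $f(t)-f(t-1)=-2c\alpha t^{\alpha-1}$. This equation has a unique solution in $t^\alpha\CC[[1/t]]$. By the Euler--Maclaurin formula, its coefficient of $t^{\alpha-2n}$ is $-2c\binom{\alpha}{2n}B_{2n}$, where $B_{2n}$ are the Bernoulli numbers. Since $\alpha\notin\mathbb{Z}$, these coefficients grow factorially, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{algthm}]
The cubic differential $dz^3=[X',X'']\,ds^3$ on $\cS$ has order $a+b-3$ at a point with exponents $(a,b)$. Its degree is $6g-6$, where $g$ is the genus. By Lemma \ref{ramph}, its order is at most $-3$ at every non-regular point. Such points exist, since $X$ has poles. Hence $g=0$, and there is either one pole of order $6$ or two poles of order $3$.

So $\partial/\partial z$ is a holomorphic vector field on $\cS$ which vanishes at the non-regular points. Define the affine curvature $k$ by $X_{zzz}=-kX_z$. It is holomorphic at the regular points. It is also holomorphic at the other ones, because $\partial/\partial z$ does not lower the order of a function there. Thus $k$ is constant and the curve is a conic. Being closed, $\partial\Omega$ is an ellipse.
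\end{proof}

\section{Rigidity of ellipses and dissipative billiards}

It remains to put the pieces together.

\begin{theorem}\label{main}
Let $\Omega$ be strongly convex with real-analytic boundary. Suppose that $T$ has a meromorphic first integral $H$ on $\cP$, which extends meromorphically to a neighbourhood of one point of the diagonal. Then $\Omega$ is an ellipse.
\end{theorem}

\begin{proof}
Suppose not. By Lemma \ref{exists} there is a heteroclinic point, so $\partial\Omega$ is algebraic by Theorem \ref{hetero}. At a generic diagonal point near the given one, $H$ or $1/H$ is holomorphic, and it is invariant by the identity theorem. By Theorem \ref{algthm}, $\Omega$ is an ellipse, a contradiction.
\end{proof}

Fix an origin inside $\Omega$. For $\lambda\in(0,1)$, the dissipative symplectic billiard map $T_\lambda$ of \cite{BBFN} sends $(t_0,t_1)$ to the pair $(t_1,t_2)\in\cP$ for which $\gamma(t_2)-\lambda\gamma(t_0)$ is parallel to $\gamma'(t_1)$. For a disc centred at the origin, $\cos^2(t_1-t_0)$ is a Lyapunov function for every $\lambda$. By affine invariance, every centred ellipse has such a function.

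\begin{corollary}\label{lyap}
Let $\Omega$ be strongly convex with real-analytic boundary. Suppose that a non-constant real-analytic function $H$ on the closure of $\cP$ satisfies $H\circ T_\lambda\le H$ for a sequence $\lambda\to1$. Then $\Omega$ is an ellipse.
\end{corollary}

\begin{proof}
In the limit, $H\circ T\le H$. The map $T$ preserves the finite measure $\omega$, so the two sides have the same integral and are equal. Theorem \ref{main} applies.
\end{proof}

\end{document}
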